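\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{theoremX}{Theorem}
\renewcommand{\thetheoremX}{\Alph{theoremX}}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\A}{\mathbb A}
\newcommand{\G}{\mathbf G}
\newcommand{\B}{\mathcal B}
\newcommand{\W}{\mathcal W}
\newcommand{\tr}{\operatorname{tr}}

\title{Products in Every Order in Quasirandom Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Take random elements $g_1,\dots,g_k$ of a quasirandom group, and form all products of two or more of them, without repetitions and in every order. We prove that the $g_i$ are almost independent of this list of products. We also prove that every dense subset of a large simple or $\varepsilon$-quasirandom group contains the $g_i$ and all these products, for a positive proportion of the tuples. Bergelson and Tao obtained the case $k=2$.
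\end{abstract}

\maketitle

\section{Introduction}

A finite group is quasirandom when it has no small nontrivial representation. Gowers \cite{Gow08} showed that every dense subset of such a group contains elements $g_1,\dots,g_k$ together with their increasing products $g_{i_1}\cdots g_{i_r}$, $i_1<\dots<i_r$. This is a density version of Folkman's theorem. Allowing other orders creates dependencies, since $xy$ and $yx$ are conjugate. Bergelson and Tao \cite{BT14} proved that this is the only constraint on $(x,y,xy,yx)$, and deduced that dense sets contain many such quadruples. Austin \cite{Aus15} gave polynomial bounds, and colouring versions appear in \cite{BM98,Bow24}.

The known arguments are tailored to particular patterns, as Tao remarks in \cite{Tao13}. To our knowledge, the fifteen products of three elements have not been handled, even in $\mathrm{PSL}_2(p)$. Here we treat any number of elements.

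\begin{definition}
A finite group $G$ is \emph{$D$-quasirandom} if its nontrivial irreducible complex representations have degree at least $D$. Following \cite{BS25}, for a fixed small $\varepsilon>0$ we say \emph{$\varepsilon$-quasirandom} when $D=|G|^\varepsilon$. We write $\W_k$ for the set of nonempty positive words in $x_1,\dots,x_k$ in which no letter is repeated.
\end{definition}

The first main result extends the theorem of Bergelson and Tao to all $k$.

\begin{theoremX}\label{A}
Fix $k\ge1$ and $\eta>0$, and let $D$ be sufficiently large. If $G$ is $D$-quasirandom and $f_w\colon G\to\mathbb C$, $w\in\W_k$, are bounded by $1$, then
\[
\Big|\E_{\mathbf g\in G^k}\prod_{w\in\W_k}f_w(w(\mathbf g))-\prod_{i=1}^k\E f_{x_i}\cdot\E_{\mathbf g\in G^k}\prod_{|w|\ge2}f_w(w(\mathbf g))\Big|\le\eta .
\]
\end{theoremX}

The longer words satisfy relations besides conjugacy. In $\mathrm{SL}_2(p)$, the function $f(x)=e^{2\pi i x_{11}/p}$ has mean $o(1)$, but the Amitsur--Levitzki identity gives
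\[
\prod_{\sigma\in\mathrm{Sym}(4)}f(g_{\sigma(1)}g_{\sigma(2)}g_{\sigma(3)}g_{\sigma(4)})^{\operatorname{sgn}\sigma}=1 .
\]
So the second main result does not follow from a product formula.

\begin{theoremX}\label{B}
Fix $k\ge1$ and $\delta,\varepsilon>0$. There is $c>0$ such that the following holds for every sufficiently large group $G$ which is nonabelian simple or $\varepsilon$-quasirandom. If $A\subseteq G$ and $|A|\ge\delta|G|$, then for at least $c|G|^k$ tuples $\mathbf g$ the elements $w(\mathbf g)$, $w\in\W_k$, are distinct and all lie in $A$.
\end{theoremX}

Both theorems come from a statement about actions. Let $T_1,\dots,T_d$ be commuting measure-preserving actions of $G$ on a probability space $(X,\mu)$, each of them either a left or a right action. For $I\subseteq\{1,\dots,d\}$ put $T_I^g=\prod_{i\in I}T_i^g$.

\begin{theoremX}\label{C}
Fix $d\ge1$ and $\delta,\varepsilon,\eta>0$.
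\begin{enumerate}
\item[(a)] If $G$ is $D$-quasirandom with $D$ sufficiently large, and $|f_I|\le1$, then $F(g)=\int\prod_I f_I(T_I^gx)\,d\mu(x)$ satisfies $\E_g|F(g)-\E F|^2\le\eta$.
\item[(b)] There is $c=c(d,\delta,\varepsilon)>0$ such that, if $G$ is as in Theorem \ref{B}, $|G|$ is sufficiently large, and $\mu(A)\ge\delta$, then $\mu\big(\bigcap_I(T_I^g)^{-1}A\big)\ge c$ for all but $\eta|G|$ elements $g$.
\end{enumerate}
\end{theoremX}

Results of this kind for corners in $G\times G$ are due to Austin \cite{Aus16} and to Bergelson, Robertson and Zorin-Kranich \cite{BRZ17}. Our proofs give no explicit rates. We do not know whether Theorems \ref{B} and \ref{C}(b) hold for all sufficiently quasirandom groups.

The group theory comes from Barbieri and Sabatini \cite{BS25}. Their idea is that a noncentral minimal normal subgroup of a quasirandom group has to be large. It is a large module for a group with a large simple quotient, or it has very many simple factors, or else it splits off by the Schreier conjecture. We turn these alternatives into a bound on character values (Lemma \ref{ratio}). From this we show that every function on $G$ is Gowers uniform along most cosets of cyclic subgroups (Theorem \ref{unif}).

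Several other ideas are borrowed. Averaging over abelian subgroups was used for three-term progressions by Tao \cite{Tao13}; see also \cite{Pel18,BHR22}. The passage from dual functions to frequencies is modelled on Peluse's degree lowering \cite{Pel19}, and Lemma \ref{rank} uses the rank bound of \cite{BDWY11}. The interplay of left and right multiplication is familiar from \cite{DELLM22}, and finite multifunctions arise here as covers do in \cite{DD24}. The use of Engel identities for unipotent groups goes back to Heineken \cite{Hei62}.

Section \ref{sec2} collects the facts we need on characters, ultraproducts and polynomials. Section \ref{sec3} proves the uniformity theorem, and the main theorems are deduced in Section \ref{sec4}.

\section{Preliminaries}\label{sec2}

\subsection{Character ratios}

Let $S$ be a nonabelian finite simple group. For $y\in S$, let $o_S(y)$ be the order of $y$, and let $\kappa_S(y)$ be the maximum of $|\psi(y)|/\psi(1)$ over the nontrivial irreducible characters $\psi$. We use the same notation for $y$ in a group with quotient $S$.

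\begin{theorem}\label{simple}
The following hold as $|S|\to\infty$.
\begin{enumerate}
\item[(i)] For fixed $m,n\ne0$, the law of $g^mh^n$ tends to the uniform law in total variation \cite[Theorem 1]{LST19}.
\item[(ii)] For a fixed nontrivial word $w$, $\kappa_S(w(\mathbf g))\to0$ in probability \cite[Theorem 6]{LST19}.
\item[(iii)] If $S$ is of Lie type and bounded rank, then $\kappa_S(y)\le C|S|^{-c}$ for all $y\neq1$, where $C,c>0$ depend only on the rank \cite{Glu95}.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{ratio}
Let $G$ be $D$-quasirandom, $D\ge2$, and let $\chi$ be a nontrivial irreducible character. There is a simple quotient $S$ of $G$ such that one of the following holds.
\begin{enumerate}
\item[(a)] $|\chi(y)|/\chi(1)\le D^{-1/2}+\kappa_S(y)^{1/2}+o_S(y)^{-1/4}$ for all $y$.
\item[(b)] $|G|\ge60^D$, and $|\chi(y)|/\chi(1)\le2^{2-t}$ whenever $t!\le o_S(y)$.
\end{enumerate}
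\end{lemma}

\begin{proof}
We make two observations. Suppose that $G$ acts nontrivially on an elementary abelian $p$-group $A$, and let $S$ be a simple quotient of $G/C_G(A)$. If $m=|A:C_A(y)|>1$, then $y$ has order less than $m$ on $[A,y]$, and so order at most $mp\le m^2$ on $A$. Hence
\begin{equation}\label{module}
|A:C_A(y)|\ge o_S(y)^{1/2}.
\end{equation}
Suppose instead that $G$ permutes transitively the $r>1$ factors of a nonabelian chief factor $T^r$, and let $S$ be a simple quotient of this permutation group. Then $r>D$, so $|G|\ge60^D$. If $t!\le o_S(y)$, then $y$ has a cycle $J$ of length at least $t$ on the factors.

\emph{Suppose that $\chi$ is imprimitive.} Then $|\chi(y)|/\chi(1)$ is at most the proportion of fixed points of $y$ in a primitive action on a set $\Omega$, $|\Omega|>D$. We may take the action faithful and assume that $y$ fixes a point $\omega$. Let $N$ be a minimal normal subgroup. The proportion of fixed points is the probability that $v=u^yu^{-1}$ lies in $N_\omega$, for uniform $u\in N$.

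If $N$ is abelian, then it is regular and noncentral, and \eqref{module} gives (a). If $N$ is nonabelian simple, then $G=N\times C_G(N)$, because $G$ is perfect and $\mathrm{Out}(N)$ is solvable. The nontrivial constituents of the permutation character are nontrivial on $N$, so the proportion is at most $|\Omega|^{-1}+\kappa_N(y)$.

Let $N=T^r$ with $r>1$. Any $|J|-1$ coordinates of $v$ in $J$ are uniform and independent, and the coordinates in $J$ are independent of those outside. If $N_\omega$ projects to a proper subgroup of each factor, the probability is at most $2^{1-|J|}$. Otherwise, by Scott's lemma, $N_\omega$ is a product of full diagonal subgroups, each involving at least two factors. The coordinates outside $J$ then leave at most $|T|^{|J|/2}$ possibilities inside $J$, and the probability is at most $|T|^{1-|J|/2}$. This gives (b).

\emph{Suppose that $\chi$ is primitive.} We may take $\chi$ faithful, so that abelian normal subgroups lie in $Z=Z(G)$. Let $N/Z$ be minimal normal in $G/Z$; it is noncentral by Gr\"un's lemma. The restriction of $\chi$ to $N$ is homogeneous. By Clifford theory its constituent extends to a unitary projective representation $\rho$ of $G$ on a space $U$, and $|\chi(y)|/\chi(1)\le|\tr\rho(y)|/\dim U$.

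If $N/Z$ is abelian, then $Z(N)=Z$, and $\mathrm{End}(U)$ has a basis indexed by $N/Z$ which $G$ permutes monomially. So $|\tr\rho(y)|^2\le|C_{N/Z}(y)|$, and \eqref{module} gives (a). If $N/Z$ is nonabelian simple, then $G=NC_G(N)$ as above. Now $|\tr\rho|^2$ is a character of $S=N/Z$, of degree more than $D$, containing the trivial character once, and (a) follows. If $N/Z=T^r$ with $r>1$, then $\rho(y)$ permutes the $r$ tensor factors of $U$, which have dimension at least $2$. The cycle $J$ gives $|\tr\rho(y)|\le2^{1-|J|}\dim U$, and (b) follows.
\end{proof}

\begin{corollary}\label{powers}
\begin{enumerate}
\item[(i)] For fixed $n\ne0$ and $D$-quasirandom $G$, we have $\max_{\chi\ne1}\E_g|\chi(g^n)|/\chi(1)\to0$ as $D\to\infty$.
\item[(ii)] There is $r=r(\varepsilon)$ such that every group $G$ as in Theorem \ref{B} carries a probability measure $\nu$ with the following property. For fixed $n_1,\dots,n_r\ge1$ and independent $h_i\sim\nu$, the law of $h_1^{n_1}\cdots h_r^{n_r}$ tends to uniform in total variation as $|G|\to\infty$.
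\end{enumerate}
\end{corollary}

\begin{proof}
Simple quotients of $G$ have order more than $D$. By Theorem \ref{simple}(ii), $\kappa_S(g^n)\to0$ and $o_S(g^n)\to\infty$ in probability, so (i) follows from Lemma \ref{ratio}.

For simple groups, (ii) is Theorem \ref{simple}(i), with $\nu$ uniform. Let $G$ be $\varepsilon$-quasirandom and large. By \cite[Theorem A]{BS25}, the quotient of $G$ by its solvable radical is a direct product of simple groups of Lie type of bounded rank. Each has order at least $|G|^\varepsilon$, so a maximal torus of it contains an element of order at least $|G|^c$, where $c=c(\varepsilon)>0$. Choose $h\in G$ projecting to such an element in every factor, and let $\nu$ be uniform on its conjugacy class. Case (b) of Lemma \ref{ratio} cannot occur. So $|\chi(h^n)|\le|G|^{-c'}\chi(1)$ once $|G|$ is large in terms of $n$, where $c'=c'(\varepsilon)>0$. By Plancherel, the squared $L^2$ distance between the density of the product and $1$ is at most $|G|^{1-2c'r}$. Take $r>1/c'$.
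\end{proof}

\subsection{Ultraproducts}

Until the end of Section \ref{sec3}, $\G$ is an ultraproduct of $D$-quasirandom groups with $D\to\infty$, and $\mu$ is its Loeb measure. Spaces of parameters also carry Loeb measure. We use Fubini's theorem for Loeb measures freely (see \cite{BT14,ES12}), and we ignore null sets. Integers are standard unless we say otherwise, and $\langle g\rangle$ is the internal cyclic group generated by $g$.

\begin{lemma}\label{mix}
Let $g$ be uniform. Let $y=g^n$ with $n\ne0$, or let $y$ be uniform in $\langle g\rangle$. Averaging over the translations by $y$ has infinitesimal norm on the functions of mean zero. Moreover, a given countably generated $\sigma$-algebra on $\G$ is independent of its left translate, and of its right translate, by almost every $y$.
\end{lemma}

\begin{proof}
The operator is central, with eigenvalues $\E\chi(y)/\chi(1)$. For $y=g^n$ use Corollary \ref{powers}(i). In the other case use $0\le\E_{y\in\langle g\rangle}\chi(y)\le\E_{i,j\le N}\chi(g^{i-j})$ and let $N\to\infty$.

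Now let $f_1,f_2$ be bounded, $\int f_2=0$, and put $F_{i,u}(x)=f_i(x)\overline{f_i(xu)}$. Then
\[
\E_y\Big|\int f_1(x)f_2(yx)\Big|^2=\E_u\E_y\int F_{1,u}(x)F_{2,u}(yx)=\E_u\int F_{1,u}\int F_{2,u}.
\]
By Gowers's mixing inequality \cite[Lemma 1.3]{Tao13}, $\int F_{2,u}=0$ for almost every $u$.
\end{proof}

In particular, for almost every $g$, a given set has density equal to its measure on almost every orbit of $g^n$.

Let $w_\theta(x)$ be a bounded function, jointly measurable in a parameter $\theta$ and $x\in\G$. Write
\begin{equation}\label{noise}
w_\theta=\bar w_\theta+N_\theta,
\end{equation}
where $\bar w$ is the conditional expectation on the product of the two Loeb $\sigma$-algebras. All the $\bar w_\theta$ are measurable for a single countably generated $\sigma$-algebra. Any fixed function is orthogonal to almost every $N_\theta$, so $\langle N_\theta,N_{\theta'}\rangle=0$ for almost every pair. Conversely, if a bounded family $v_\theta$ satisfies $\langle v_\theta,v_{\theta'}\rangle=0$ for almost every pair, then any fixed function is orthogonal to almost every $v_\theta$, by Bessel's inequality.

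We will meet measurably chosen families of subsets in the orbits of a measure-preserving transformation, each subset having positive lower density and any two having finite intersection. An orbit has at most $1/\delta$ such subsets of lower density at least $\delta$. Marking one or several of them gives a finite measure-preserving extension, to which the theorems of Birkhoff and Poincar\'e apply. We call this \emph{recurrence}. It shows that almost every point lies in at most one of the subsets. It also shows that the intersection of one of them with a measurable set has a density, which is positive unless the intersection is empty.

\subsection{Cubes}

A random \emph{$s$-cube} has vertices $k^\omega x=k_1^{\omega_1}\cdots k_s^{\omega_s}x$, $\omega\in\{0,1\}^s$, where $x,g$ are uniform in $\G$ and $k_1,\dots,k_s$ are uniform in $\langle g\rangle$. Conjugating $g$ by $x$ shows that the right cube $(xk^\omega)_\omega$ has the same law. With $\mathcal C$ denoting complex conjugation, put
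\[
\|f\|_s^{2^s}=\E\prod_\omega\mathcal C^{|\omega|}f(k^\omega x).
\]
This is an average of the Gowers norms \cite{Gow01} of $f$ on cosets. It is a seminorm and satisfies the Gowers--Cauchy--Schwarz inequality.

We also use the following standard consequence of $s$ applications of Cauchy--Schwarz. Let a finite abelian group have $s$ commuting measure-preserving actions on a probability space. If $F,F_1,\dots,F_s$ are bounded by $1$ and $F_i$ is invariant under the $i$-th action, then
\begin{equation}\label{CS}
|\E\,F F_1\cdots F_s|^{2^s}\le\E_{p,t}\prod_\omega\mathcal C^{|\omega|}F(t^\omega p).
\end{equation}

Let $\T=\mathbb R/\Z$, let $\A$ be its ultrapower, and let $\xi\colon\G\to\A$ be internal. An \emph{atom} of $\xi$ is a value taken with positive probability. A cube is \emph{balanced} if
\[
\partial_k\xi(x):=\sum_\omega(-1)^{|\omega|}\xi(k^\omega x)=0 .
\]
The probability that a cube is balanced and contained in a set $E$ is the mean of $\|1_E\,\lambda(\xi)\|_s^{2^s}$ over the characters $\lambda$ of $\T$. Gowers--Cauchy--Schwarz therefore gives, globally or inside one coset,
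\begin{equation}\label{inside}
\Pr(\text{balanced, contained in }E)\ge\Pr(\text{balanced},\ x\in E)^{2^s}.
\end{equation}

\subsection{Polynomials}

Let $V$ be a $\Q$-vector space and fix $d$. A \emph{multifunction} has as values multisets of a fixed number $b$ of elements of $V$. A multifunction on $\Z^r$ \emph{splits} if it is the union of $b$ polynomials of degree at most $d$ in each variable.

\begin{lemma}\label{split}
Let $\Sigma$ be a multifunction on $\Z^r\times\Z$. If it splits on every $\Z^r\times\{m\}$, and on $\{u\}\times\Z$ for a Zariski dense set of $u$, then it splits.
\end{lemma}

\begin{proof}
Order the polynomials on the layers $m=0,\dots,d$ in all possible ways, and interpolate in $m$. This gives finitely many candidate splittings. One of them is correct on $\{u\}\times\Z$ for a Zariski dense set of $u$. On each layer, it then agrees with one ordering of the given polynomials on a Zariski dense set, hence everywhere.
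\end{proof}

\begin{lemma}\label{engel}
For every $s$ there is $m$ with the following property. Let $h_1,\dots,h_m$ lie in an associative $\Q$-algebra $\mathcal R$, and let $W\ge1$. If $(h_i-1)^s=0$ for all $i$, and $(y^W-1)^s=0$ for all $y$ in the group generated by the $h_i$, then $(h_1-1)\cdots(h_m-1)=0$.
\end{lemma}

\begin{proof}
Let $X_i=\log h_i$, and let $\mathfrak g$ be the Lie algebra they generate. For $y=\prod_j\exp(t_jX_{i_j})$, the identity $(y^W-1)^s=0$ is polynomial in the $t_j$ and holds on the integers. So it holds in the subgroup of $\mathcal R[t]^\times$ generated by all $\exp(p(t)X_i)$, $p\in t\Q[t]$. Taking products and commutators, and substituting for $t$, we find in this subgroup an element $1+t^eY+O(t^{e+1})$ for each $Y\in\mathfrak g$. The lowest term of the identity gives $Y^s=0$.

Hence $\mathfrak g\ltimes\mathcal R$, where $\mathcal R$ is an abelian ideal under left multiplication, is a $(3s-1)$-Engel Lie algebra. By Zelmanov's theorem \cite{Zel88}, an $n$-Engel Lie algebra in characteristic zero is nilpotent of class bounded in terms of $n$. So all products of $m=m(s)$ elements of $\mathfrak g$ vanish in $\mathcal R$. Finally, $h_i-1$ is a polynomial in $X_i$ without constant term.
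\end{proof}

\section{Uniformity along cyclic subgroups}\label{sec3}

\begin{theorem}\label{unif}
If $f\colon\G\to\mathbb C$ is bounded and measurable with mean zero, then $\|f\|_s=0$ for every $s\ge1$.
\end{theorem}

We derive this from an exact statement, whose proof takes the rest of the section.

\begin{proposition}\label{exact}
If $\xi\colon\G\to\A$ is internal and has no atoms, then for every $s\ge1$ almost no $s$-cube is balanced.
\end{proposition}

\subsection{Reduction to Proposition \ref{exact}}

The case $s=1$ of Theorem \ref{unif} is Lemma \ref{mix}. Let $s\ge2$, and assume the theorem for $s-1$. We first record a consequence.

\smallskip
\noindent$(*)$ \emph{Let $f_\omega$, $\omega\in\{0,1\}^s$, be bounded. If one of them is $1$ and an adjacent one has mean zero, then $\int\prod_\omega f_\omega(k^\omega x)\,dx=0$ for almost every $(g,k)$. The same holds for right cubes.}
\smallskip

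By symmetry, let $f_0$ have mean zero and $f_{(0,\dots,0,1)}=1$. Square the integral as in Lemma \ref{mix}, and apply \eqref{CS} to the actions $(x,k_i)\mapsto(tx,t^{-1}k_i)$, $i<s$. This bounds the mean square by a multiple of $\E_u\|f_0(\cdot)\overline{f_0(\cdot\,u)}\|_{s-1}=0$.

Suppose that $|f|\le1$, $\int f=0$ and $\|f\|_s>0$. For $\theta=(g',l)$ with $l\in\langle g'\rangle^s$, put $\Psi_\theta(x)=\prod_{\omega\ne0}\mathcal C^{|\omega|}f(l^\omega x)$. By $(*)$, almost every $\Psi_\theta$ has mean zero. The function $F=\E_\theta\Psi_\theta$ is nonzero, since $\int fF>0$. Gowers--Cauchy--Schwarz applied to $\int\overline FF$ gives $\|F\|_s>0$. As $F=\E_\theta\bar\Psi_\theta$, some $F_0$ in the essential range of $\theta\mapsto\bar\Psi_\theta\in L^2(\G)$ has mean zero and $\|F_0\|_s>0$.

For $k\in\langle g\rangle^{s-2}$, write $\Delta_kF_0(x)=\prod_\omega\mathcal C^{|\omega|}F_0(xk^\omega)$. For a set of $(g,k)$ of positive measure, $\Delta_kF_0$ has $U^2$ norm bounded below on a positive proportion of the cosets $x\langle g\rangle$. Fix such a pair outside the null sets below. Choosing a large Fourier coefficient on each of these cosets, we obtain an internal $\varphi$ such that $\langle\Delta_kF_0,\varphi\rangle>0$. It vanishes on the other cosets, and on its support it satisfies $|\varphi|=1$ and
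\[
\varphi(xg)=e^{2\pi i\xi(x)}\varphi(x),\qquad\xi(xg)=\xi(x).
\]
The function $\xi$ has no atom on the support. Indeed, an atom would give $\Delta_kF_0$ a nonzero component in one eigenspace of $\langle g\rangle$. Then $\E_{t\in\langle g\rangle}|\int\Delta_t\Delta_kF_0|^2>0$, contrary to $(*)$. Extend $\xi$ injectively off the support.

For a set of $\theta$ of positive measure, $\bar\Psi_\theta$ is so close to $F_0$ that $\langle\Delta_k\bar\Psi_\theta,\varphi\rangle\ne0$. Expand $\Delta_k\Psi_\theta-\Delta_k\bar\Psi_\theta$ using \eqref{noise}. For each term $v_\theta$, the inner product $\langle v_\theta,v_{\theta'}\rangle$ is an integral over $(s-2)$-cubes in which one function is $N_\theta\overline{N_{\theta'}}$ or its conjugate. This function has mean zero, so the inner product vanishes almost surely by $(*)$. Hence $\langle v_\theta,\varphi\rangle=0$ almost surely, and
\[
\E_\theta\Big|\int\overline{\varphi(x)}\prod_{\omega\ne0}\mathcal C^{|\omega|}\Delta_kf(l^\omega x)\,dx\Big|^2>0 .
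\]
By Cauchy--Schwarz on the cosets $\langle g'\rangle x$, the left side is at most an average over $(s+1)$-cubes with $\varphi$ at one vertex. So $\|\varphi\|_{s+1}>0$. Averaging the left cubes in $\|\varphi\|_{s+1}$ over right translation by $\langle g\rangle$ removes those which are not balanced for $\xi$. This contradicts Proposition \ref{exact}. \qed

\subsection{Three lemmas}

We prove Proposition \ref{exact} by induction. For $s=1$, apply the norm bound of Lemma \ref{mix} to the level sets of $\xi$ and sum. From now on, assume that the proposition holds for $s=d\ge1$, and that $\xi$ is a counterexample for $s=d+1$. Cubes now have dimension $d+1$.

\begin{lemma}\label{edge}
Let $\eta_\omega\colon\G\to\A$ be internal. For almost every cube with $\sum_\omega\eta_\omega(k^\omega x)=0$, either every $\eta_\omega(k^\omega x)$ is an atom of $\eta_\omega$, or none is.
\end{lemma}

\begin{proof}
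Otherwise, by symmetry, with positive probability the value at $(0,\dots,0,1)$ is a fixed $\gamma$, while $x$ lies in an internal set $Y$ on which $\eta_0$ has no atoms. The relation reads $\eta_0(x)+\gamma+\sum_{i\le d}\zeta_i=0$, where $\zeta_i$ is invariant under $(x,k_i)\mapsto(tx,t^{-1}k_i)$. By \eqref{CS}, with positive probability this event holds at all $2^d$ translates under these actions. Their alternating sum gives a $d$-cube in $Y$ which is balanced for $\eta_0$. Redefining $\eta_0$ injectively off $Y$, we contradict the inductive hypothesis.
\end{proof}

\begin{lemma}\label{rank}
Let $g$ have infinite order. Suppose that a positive proportion of the right cubes with steps in $\langle g\rangle$ are balanced and contained in $E_0$. Then there is $Y\subseteq E_0$ of positive measure whose $\xi$-values on almost every orbit $xg^{\Z}$ span a finite-dimensional subspace of $\A\otimes\Q$.
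\end{lemma}

\begin{proof}
We may take $E_0$ internal. The proportion is a mean of Gowers norms, so it does not decrease when each step is replaced by $g^{i-i'}$, with $i,i'$ uniform in $[1,M]$. Cut the cosets of $\langle g\rangle$ into intervals of length $N=KM$, where $K$ is a large constant. For large $M$, a positive proportion of these intervals contain at least $cN^{d+2}$ balanced cubes in $E_0$ with distinct vertices. Here and below the constants do not depend on $M$.

In such an interval, repeatedly delete the points lying in fewer than $cN^{d+1}/2$ remaining cubes. Some points survive. Two points share $O(N^d)$ cubes, so there are at least $c'N$ survivors. Let $H$ be the signed incidence matrix of the remaining cubes and points. After normalizing the diagonal to $1$, the other entries of $H^TH$ are $O(1/N)$. Its Hilbert--Schmidt distance from the identity is then bounded, and so is $\dim\ker H$. Every linear functional of the $\xi$-values lies in $\ker H$, so these values span a space of bounded dimension $R$.

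The set of all survivors has measure bounded below. For a fixed set $J$ of $R+1$ integers, the probability that all $xg^j$, $j\in J$, survive and have independent values is $O_J(1/N)$. Independence of these values is a measurable event, hence internal up to a null set. Letting $N\to\infty$, countable saturation gives $Y$.
\end{proof}

Fix $W\ge1$. Given $g$, write $Rx=xg^W$, and call the orbits of $R$ \emph{columns}. A \emph{block system} is a measurable partial equivalence relation $\sim$ whose classes, the \emph{blocks}, are subsets of columns of positive lower density. An element $e$ \emph{preserves blocks on} a set $Z$ if $x\sim x'\Leftrightarrow ex\sim ex'$ for $x,x'\in Z$. Let $\theta=(g',k_1,\dots,k_r)$ be random, with $g'$ uniform in $\G$ and each $k_i$ uniform in $\langle g'\rangle$. By \emph{translates} we mean left translates by the countable group generated by the entries of $\theta$.

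\begin{lemma}\label{blocks}
Let $E_0$ be measurable, and let $Z_{j,\theta}$, $j\in\mathbb N$, be measurable families of sets. For almost every $g$, the following holds for every block system. Suppose that:
\begin{enumerate}
\item[(a)] the blocks meet $E_0$ in positive measure;
\item[(b)] every subset of $E_0$ of positive measure meets in positive measure, for a positive proportion of $\theta$, some $Z_{j,\theta}$ on which some $k_i$ or $g'^n$, $n\ne0$, preserves blocks.
\end{enumerate}
Then there are $E\subseteq E_0$ of positive measure and a nonzero measurable weight $\psi\ge0$ on the blocks, with the following property for almost every $\theta$. If $A\subseteq E$ lies in the $\sigma$-algebra generated by the translates of $E$ and the $Z_{j,\theta}$, then $A\cap U$ has density $\psi(U)\mu(A)$ in its column, for almost every block $U$.
\end{lemma}

\begin{proof}
By countable iteration, choose a countably generated $\sigma$-algebra $\B\ni E_0$ with the following property. If $w_\theta$ is the indicator of a finite intersection of translates of generators of $\B$ and of sets $Z_{j,\theta}$, then $\bar w_\theta$ is $\B$-measurable. Let $N_\theta=w_\theta-\bar w_\theta$. By Lemma \ref{mix}, for almost every $g$ and all $j\ne0$, $\B$ is independent of $R^j\B$, and
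\[
\big\langle N_\theta\cdot N_\theta\circ R^j,\ N_{\theta'}\cdot N_{\theta'}\circ R^j\big\rangle=\langle N_\theta,N_{\theta'}\rangle^2=0
\]
for almost every pair $\theta,\theta'$. Fix such a $g$.

Let $\mathcal H$ be the $L^2$ space of pairs consisting of a point and a block in its column. For real $w$, let $\Pi w\in\mathcal H$ assign to $U$ the average of $w1_U$ along the column. By recurrence,
\[
\langle\Pi w,\Pi w'\rangle=\lim_{J\to\infty}\frac1J\sum_{j=1}^J\int w(x)w'(R^jx)1_{x\sim R^jx}\,dx .
\]
It follows that $\Pi N_\theta=0$ for almost every $\theta$, and that $\|\Pi w\|\le\|w\|_1$ when $w$ is $\B$-measurable. Hilbert spaces have the Radon--Nikodym property. So there is a bounded, separably valued, $\B$-measurable $\pi\colon\G\to\mathcal H$ with $\Pi w=\int w\pi$ for $\B$-measurable $w$. For almost every $\theta$, the same formula then holds on the $\sigma$-algebra generated by the translates of $\B$ and the $Z_{j,\theta}$.

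Suppose that $e$, as in (b), preserves blocks on $Z=Z_{j,\theta}$. Then $\langle\Pi1_A,\Pi1_{A'}\rangle=\langle\Pi1_{eA},\Pi1_{eA'}\rangle$ for all sets $A,A'$ of the form $Z\cap B_1\cap e^{-1}B_2$, with $B_1,B_2\in\B$. Hence
\[
\langle\pi(x),\pi(x')\rangle=\langle\pi(ex),\pi(ex')\rangle\quad\text{for almost all }x,x'\in Z .
\]
So the law of $(\pi(x),\pi(ex))$, $x\in Z$, is supported on the graph of an isometry. But for almost every $\theta$ the variables $\pi(x)$ and $\pi(ex)$ are independent, and a product measure charges such a graph only at pairs of atoms. Therefore $\pi(x)$ is an atom of $\pi$ for almost every $x\in Z$, and by (b) for almost every $x\in E_0$. By (a), $\Pi1_{E_0}\ne0$. So $\pi$ equals some $\psi\ne0$ on a set $E\subseteq E_0$ of positive measure.
\end{proof}

\subsection{Polynomial branches}

Let $\Gamma\le\A$ be a countable divisible subgroup containing the torsion, so that $V=\A/\Gamma$ is a $\Q$-vector space. A \emph{branch} of a sequence in $V$ is a polynomial of degree at most $d$ which agrees with it on a set of positive lower density. The points of this set \emph{lie on} the branch.

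\begin{lemma}\label{branch}
For some $\Gamma$ and $W$, with positive probability over $x$ and $g'$, the point $x$ lies on a branch of $n\mapsto\xi(g'^{Wn}x)$.
\end{lemma}

\begin{proof}
Let $E_0$ be the set of $x$ which are the base point of a positive proportion of balanced cubes. By \eqref{inside}, we can fix a generic $g$ to which Lemma \ref{rank} applies. Put $Rx=xg$. Choose $\Gamma$ to contain the atoms of all the functions $\eta=\sum c_m\,\xi\circ R^m$, $c_m\in\Z$.

Call a measurable set $Y$ \emph{irreducible} if its values span a finite-dimensional subspace of $V$ on each column, and every measurable subset of $Y$ spans the same subspace on the columns it meets. Minimizing the dimension shows that $E_0$ contains an irreducible set of positive measure. Two irreducible sets span the same subspace on every column where they meet. So each point in the essential union of the irreducible sets has a well-defined subspace. Let the blocks consist of the points of a column with the same subspace. A measurable set meeting a block spans its subspace.

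Let $\theta=(g',l,k)$ with $l,k\in\langle g'\rangle^{d+1}$. For a $(d+1)$-tuple $u$ of its entries, let $Z_u=\{x:\partial_u\xi(x)=0\}$. If $R^mx\in Z_k$ whenever $c_m\ne0$, then $\partial_k\eta(x)=0$. By Lemma \ref{edge}, $\eta$ then vanishes in $V$ at all the vertices or at none. Thus, within each column,
\begin{equation}\label{transport}
\text{translation by }k^\omega\text{ preserves linear relations among the values on }Z_k .
\end{equation}
In particular it preserves irreducibility, and so blocks, on $Z_k$. Lemma \ref{blocks} provides $E$ and $\psi$. Let $Y$ be the union of the blocks with $\psi>0$, and let $M(x)$ be the span of the values on $Y$ in the column of $x$. Note that the other blocks do not meet $E$. Every set $A$ as in Lemma \ref{blocks}, of positive measure, meets every block in $Y$. So the values on $A\cap Y$ span $M(x)$ in almost every column.

Let $P$ be the set of $x$ for which the cube $(l^\omega x)_\omega$ is balanced and contained in $E$. By \eqref{inside}, $\mu(P)>0$ for a positive proportion of $(g',l)$. Put $\zeta=\partial_{l_1,\dots,l_d}\xi$. Consider the rule $\xi(y)\mapsto\zeta(y)$, for $y\in P\cap Y$ in the column of $x$. By \eqref{transport}, it extends to a linear map $\Phi_x\colon M(x)\to V$. This map is injective: apply Lemma \ref{edge} to a relation $\partial_{l_1,\dots,l_d}\eta=\gamma\in\Gamma$, with constant functions on the opposite face. Let $M'(x)$ be its image.

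Cut $P$ into \emph{cells}, by intersecting it with the cosets $\langle g'\rangle x$ and the level sets of $\zeta$. On $P$ we have $\zeta(l_{d+1}x)=\zeta(x)$, and $l$ is generic. So almost every $x\in P$ lies in a cell of positive density in its coset, and is the base point of a positive proportion of balanced cubes there. Let $A_k$ be the set of $x$ for which $(k^\omega x)_\omega$ is balanced and contained in a single cell. By \eqref{inside} in each coset, $\mu(A_k)>0$ for a positive proportion of $k$.

For such $k$, every $k^\omega A_k\cap Y=k^\omega(A_k\cap Y)$ is spanning. On $A_k$ we have $\zeta(k^\omega y)=\zeta(y)$ and $\partial_k\xi(y)=0$. Hence, for almost every $x\in\G$,
\begin{equation}\label{parallel}
M'(k_ix)=M'(x)\ \text{ for all }i,\qquad\sum_\omega(-1)^{|\omega|}\Phi_{k^\omega x}^{-1}=0\ \text{ on }M'(x).
\end{equation}
When the other coordinates are fixed, the $k_i$ satisfying \eqref{parallel} form a subgroup or the empty set. A subgroup of $\langle g'\rangle$ containing a set of measure $1/q$ contains $g'^{q!}$. Treating one coordinate at a time, we obtain \eqref{parallel} for $k=(h,\dots,h)$, where $h=g'^W$ for some $W$.

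So for $x\in P\cap Y$, the sequence $n\mapsto\Phi_{h^nx}^{-1}\zeta(x)$ is a polynomial of degree at most $d$. It equals $\xi(h^nx)$ whenever $h^nx$ lies in $Y$ and in the cell of $x$. By recurrence, these $n$ have positive density. A single $W$ works for a positive proportion of $g'$.
\end{proof}

\subsection{A polynomial multifunction}

We keep $\Gamma$ and $V$ from now on.

\begin{lemma}\label{multi}
There are a multifunction $\Sigma$ on $\G$ and an integer $W\ge1$ with the following properties. The elements of $\Sigma(x)$ are measurably chosen rational combinations of countably many fixed translates of $\xi$, and $\xi(x)\in\Sigma(x)$ with positive probability. Moreover, the set
\[
C=\{g:\ m\mapsto\Sigma(zg^{Wm}a)\text{ splits for almost every }(z,a)\}
\]
has positive measure.
\end{lemma}

\begin{proof}
Take $W$ from Lemma \ref{branch}. Write $Lx=g'^Wx$, and call the orbits of $L$ \emph{rows}. Let $E_0$ be the set of $x$ which lie on a row branch for a positive proportion of $g'$. The rows through $x$ and the columns through $x$ are the same sequences. So we can fix a new generic $g$ for which the column branches meet $E_0$ in positive measure. These branches will be the blocks. Let $\theta=g'$, and let $Z_j$ be the set of $x$ such that $x$ and $L^jx$ lie on a common row branch.

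Suppose that $d+2$ points of a block $U$ lie on row branches $q_0,\dots,q_{d+1}$. By recurrence, for infinitely many $n$ their images under $L^n$ lie on the same row branches and in a single block. The $q_i(n)$ then satisfy the linear relation expressing interpolation in degree $d$, so they satisfy it for all $n$. Thus the row branches through $U$ are restrictions of one polynomial $B_U(n,m)$, and $B_U(0,\cdot)$ is the branch $U$. If $U$ meets $Z_j$, then $L^j(U\cap Z_j)$ has positive density and lies on $B_U(j,\cdot)$. So this is a column branch $U'$, and $B_{U'}$ is a shift of $B_U$. By symmetry, $L^j$ preserves blocks on $Z_j$.

Lemma \ref{blocks} provides $E$ and $\psi$. By recurrence there is $j\ge1$ such that $A=Z_j\cap E\cap L^{-j}E$ has positive measure for a positive proportion of $g'$. If $\psi(U)>0$, then $U$ meets $A$, and $L^j(A\cap U)=L^jA\cap U'$. Comparing densities gives $\psi(U')=\psi(U)$. The same argument applies with $-j$, so $U\mapsto U'$ is a bijection on the blocks of positive weight.

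Fix a small $\tau>0$, and let $\Sigma(x)$ be the multiset of values at $x$ of the column branches with $\psi\ge\tau$. It is finite, because $\mu(E)\sum_U\psi(U)\le1$ in each column. Along the orbits of $L^j$, it is the union of the polynomials $B_U(jn,0)$. Its size is invariant under $L^j$, so it is a constant $b\ge1$ by Lemma \ref{mix}. Replace $W$ by $Wj$. Then the set $C_L$ of $g'$ for which $\Sigma$ splits on almost every row has positive measure.

Now let $g$ be arbitrary, and consider the set of $x$ on whose column $\Sigma$ splits. By Poincar\'e recurrence and Lemma \ref{split}, it is invariant under $L$ for $g'\in C_L$. So it is null or conull. Let $C_R$ be the set of $g$ for which it is conull. Since $xg^{Wm}=(xgx^{-1})^{Wm}x$, the set $C_R$ has positive measure. The same dichotomy then holds for rows, and $1_{C_R}(g)=1_{C_L}(xgx^{-1})$ almost everywhere. Hence $C_R$ is invariant under conjugation up to a null set, and it agrees almost everywhere with $C$.
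\end{proof}

\subsection{From many directions to all directions}

We need a homomorphism $\lambda\colon V\to\T$ such that $\lambda\Sigma$ is measurable and $\lambda\xi$ has no atoms. Let $\lambda(v)$ be the standard part of $nv$, for a nonstandard integer $n$. We require $n\gamma\approx0$ for all $\gamma\in\Gamma$, and $\E_xe^{2\pi iqn\xi(x)}\approx0$ for all $q\ge1$. Finitely many conditions of the first kind hold to a given accuracy on a set of $n$ of positive density. The mean over $n$ of $|\E_xe^{2\pi iqn\xi(x)}|^2$ is infinitesimal, as $\xi$ has no atoms. So $n$ exists by saturation.

Let $y,z,a\in\G$, and order each of the multisets $\lambda\Sigma(zy^ja)$, $0\le j\le2d+1$. This gives $b$ sequences, whose differences of order $d+1$ form a point of $\T^{b(d+1)}$. Let $\Omega_y(z,a)$ be the multiset of the $K=(b!)^{2d+2}$ points obtained from all orderings. Call $(y,a)$ \emph{rigid} if some fixed point lies in $\Omega_y(z,a)$ for almost every $z$. Call $y$ \emph{tame} if $(y,a)$ is rigid for almost every $a$. For $g\in C$, the element $g^W$ is tame, with fixed point $0$.

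\begin{lemma}\label{tame}
For every $x\in\G$, the element $x^W$ is tame.
\end{lemma}

\begin{proof}
Fix $(y,a)$ and a generic $g'\in C_L$. For almost every $z$, the sequence $\Omega_y(L^nz,a)$ is a union of $K$ sequences $\lambda\eta(n)$, where $\eta$ is a polynomial with coordinates in $V$. By Weyl's theorem, each of these sequences is periodic or has an equidistributed coordinate. By Lemma \ref{mix}, $\Omega_y(z,a)$ and $\Omega_y(L^nz,a)$ are independent for $n\ne0$.

Suppose that some point lies in $\Omega_y(z,a)$ for all $z$ in a set $Z$ of positive measure. Since $Z$ has density $\mu(Z)$ on almost every row, one of the sequences takes this value with positive upper density, and is periodic. So $Z$ contains a full progression in almost every row. Its density on almost every orbit of $L^q$ is also $\mu(Z)$. Hence $\mu(Z)=1$, and $(y,a)$ is rigid.

Suppose instead that there is no such point. By independence, $\Omega_y(z,a)$ and $\Omega_y(L^nz,a)$ are almost surely disjoint, so none of the sequences is periodic. By equidistribution, two independent copies of $\Omega_y(z,a)$ contain points within $1/(8K^2)$ of each other with probability at most $1/4$.

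In particular, rigidity is equivalent to the presence of a periodic sequence, for almost every $z$. Now $\lambda\eta$ is periodic exactly when the nonconstant coefficients of $\eta$ lie in the subspace $\lambda^{-1}(\Q/\Z)$. So if $\eta$ depends polynomially on a further integer $t$, with degree at most $e$, then $\lambda\eta$ is periodic for all $t$ or for at most $e$ values of $t$. We apply this twice.

First let $g\in C_R$. By Lemma \ref{split}, $\Omega_y(L^nz,ag^{Wt})$ is almost surely a union of $K$ such polynomial families in $(n,t)$. By Poincar\'e recurrence, the set of $a$ with $(y,a)$ rigid is invariant under $g^W$. So it is null or conull. Consequently, for uniform $z,z',a$, the probability that $\Omega_y(z,a)$ and $\Omega_y(z',a)$ contain nearby points is $1$ if $y$ is tame, and at most $1/4$ otherwise. Using an internal approximation to $\lambda\Sigma$, we see that the tame elements form an \emph{internal} set.

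Next let $x\in\G$, $g\in C$ and $h=g^W$. For almost every $(z,a)$, the multifunction
\[
(n,t_1,\dots,t_J)\mapsto\Sigma(L^nz\,xh^{t_1}xh^{t_2}\cdots xh^{t_J}a)
\]
splits on every line parallel to an axis. So it splits, by Lemma \ref{split}. Restrict to $t_1=\dots=t_J=t$ and put $y_t=(xh^t)^W$. Then $\Omega_{y_t}(L^nz,a)$ is a union of $K$ polynomial families of degree at most $dW(2d+1)$ in $t$. Hence $y_t$ is tame for all $t$, or for at most $K'=KdW(2d+1)$ values of $t$.

Let $B$ be the internal set of $x$ such that $x^W$ is not tame, and let $\beta$ be its internal density. As $B\cap C=\emptyset$, the standard part of $\beta$ is less than $1$. Choose an internal conjugation-invariant $C_0\subseteq C$ of positive measure. For every $x\in B$ and $g\in C_0$, we have $xg^{Wt}\in B$ for all but $K'$ values of $t$. By Corollary \ref{powers}(i), averaging over the translations by $g^{Wt}$, with $g\in C_0$ and $1\le t\le N$, has infinitesimal norm on functions of mean zero. Therefore
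\[
(1-K'/N)\beta\le\beta^2+o(1)\beta .
\]
For large $N$ this forces $\beta=0$ exactly, so $B$ is empty.
\end{proof}

\subsection{End of the proof of Proposition \ref{exact}}

Let $s=2d+1$, and take $m$ from Lemma \ref{engel}. Choose generic $(a,g_1,\dots,g_m)\in\G\times C^m$. Put $h_i=g_i^W$, and let $\Lambda$ be the countable group they generate. By Lemma \ref{tame}, $(y^W,u'a)$ is rigid for all $y,u'\in\Lambda$. Let $\Gamma'\le\T$ be a countable divisible subgroup containing the torsion and the coordinates of the corresponding fixed points, and put $V'=\T/\Gamma'$. For $z\in\G$, define
\[
Q_z(u)=\sum_{v\in\lambda\Sigma(zua)}v\otimes v\in V'\otimes V'\qquad(u\in\Lambda),
\]
and extend $Q_z$ linearly to $\Q[\Lambda]$.

For almost every $z$ and all $u,y,u'\in\Lambda$, the multisets $\lambda\Sigma(zuy^{Wj}u'a)$, $0\le j\le s$, form a union of polynomials of degree at most $d$ in $V'$. The same holds with $h_i$ in place of $y^W$, since $g_i\in C$. So the ideal
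\[
\{r\in\Q[\Lambda]:\ Q_z(uru')=0\text{ for all }u,u'\in\Lambda\}
\]
contains all $(y^W-1)^s$ and all $(h_i-1)^s$. By Lemma \ref{engel}, it contains $(h_1-1)\cdots(h_m-1)$. In other words,
\[
\sum_{\omega\in\{0,1\}^m}(-1)^{|\omega|}Q_z(h_1^{\omega_1}\cdots h_m^{\omega_m})=0 .
\]
Over $\Q$, a sum of tensor squares vanishes only if every term does. Hence $\lambda\Sigma(za)$ lies, modulo $\Gamma'$, in the span of the other $2^m-1$ multisets, and this span is countable. On the other hand, $m$ applications of Lemma \ref{mix} show that the $2^m$ multisets are independent as functions of $z$. So $\lambda\Sigma$ takes its values in a fixed countable set. Then $\lambda\xi$ has an atom, a contradiction. \qed

\section{Proof of the main theorems}\label{sec4}

By the usual compactness argument, Theorem \ref{unif} has the following finite form. For fixed $s$, we have $\|f\|_s\to0$ as $D\to\infty$, uniformly over $D$-quasirandom groups and bounded functions of mean zero.

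\subsection{Proof of Theorem \ref{C}}

The point is that along a coset $g\langle h\rangle$ the actions become commuting transformations. Put $S_i=T_i^h$ if $T_i$ is a left action, and $S_i=T_i^{ghg^{-1}}$ if it is a right action. The $S_i$ commute, and with $S_I=\prod_{i\in I}S_i$ we have
\begin{equation}\label{line}
T_I^{gh^n}=T_I^gS_I^n .
\end{equation}

(a) Let $w=F-\E F$. By \eqref{line},
\[
\E|w|^2=\E_{g,h}\E_n\int\overline{w(gh^n)}\prod_If_I(T_I^gS_I^nx)\,d\mu(x),
\]
where $n$ runs over the residues modulo the order of $h$. The factor indexed by $I$ is invariant under $(x,n)\mapsto(S_I^{-t}x,n+t)$, and these $2^d$ actions commute. So \eqref{CS} and H\"older's inequality give $\E|w|^2\le\|w\|_{2^d}$. This tends to $0$.

(b) Let $A_g=\bigcap_I(T_I^g)^{-1}A$ and $F(g)=\mu(A_g)$. We use the theorem of Furstenberg and Katznelson \cite{FK78} in its uniform form, which follows from the finite version by averaging. Given $d$ and $\alpha>0$, there are $N$ and $\alpha'>0$ such that, for any $d$ commuting measure-preserving transformations $S_i$ and any set $Y$ of measure at least $\alpha$, some $1\le n\le N$ satisfies $\mu(\bigcap_IS_I^{-n}Y)\ge\alpha'$.

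By \eqref{line}, $\bigcap_IS_I^{-n}A_g\subseteq A_{gh^n}$. So if $F(g)\ge\alpha$, then for every $h$ there is $1\le n\le N$ with $F(gh^n)\ge\alpha'$.

Take $r$ and $\nu$ from Corollary \ref{powers}(ii), and iterate $r$ times, starting from $F(1)\ge\delta$. We obtain $N_r$ and $\alpha_r>0$, depending only on $d,\delta,\varepsilon$, such that for all $h_1,\dots,h_r$ there are $1\le n_i\le N_r$ with
\[
F(h_1^{n_1}\cdots h_r^{n_r})\ge\alpha_r .
\]
One tuple of exponents works with $\nu^r$-probability at least $N_r^{-r}$. By Corollary \ref{powers}(ii), $F\ge\alpha_r$ on a proportion at least $N_r^{-r}/2$ of $G$, when $G$ is large. The groups in question are $D$-quasirandom with $D\to\infty$, so (a) applies. It gives $F\ge\alpha_r/2$ outside an arbitrarily small proportion of $G$. \qed

\subsection{Proof of Theorems \ref{A} and \ref{B}}

The group $G$ has $2(k-1)$ commuting actions $T_i$ on $G^{k-1}$, by left or right multiplication on one coordinate. Let $w\in\W_k$ contain $x_k$ and at least one other letter, and let $w'$ be obtained by deleting $x_k$. Some letter is adjacent to $x_k$ in $w$, and it occurs only once. So, for a suitable $i$,
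\begin{equation}\label{absorb}
w(\mathbf y,g)=w'(T_i^g\mathbf y)\qquad(\mathbf y\in G^{k-1},\ g\in G).
\end{equation}

\begin{proof}[Proof of Theorem \ref{A}]
By \eqref{absorb}, the function $g\mapsto\E_{\mathbf y}\prod_{w\ne x_k}f_w(w(\mathbf y,g))$ has the form considered in Theorem \ref{C}(a). So it is almost constant, and $f_{x_k}$ can be replaced by its mean at a cost which tends to $0$. Repeat this for each letter.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
By Theorem \ref{simple}(ii) in a simple quotient, the values $w(\mathbf g)$ are distinct for all but $o(|G|^k)$ tuples. So we may ignore distinctness, and we work by induction on $k$. The case $k=1$ is trivial.

Let $Y\subseteq G^{k-1}$ be the set of tuples whose products all lie in $A$. By induction its density is bounded below in terms of $k,\delta,\varepsilon$. Apply Theorem \ref{C}(b) to $Y$, with $\eta=\delta/2$. For at least $\delta|G|/2$ elements $g\in A$, there are at least $c|G|^{k-1}$ tuples $\mathbf y$ such that $\mathbf y$ and all the $T_i^g\mathbf y$ lie in $Y$. For these, \eqref{absorb} shows that $w(\mathbf y,g)\in A$ for every $w\in\W_k$.
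\end{proof}

\end{document}
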